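\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}

\newcommand{\Sot}{\mathsf{S}^1_2}
\newcommand{\Tot}{\mathsf{T}^1_2}
\newcommand{\PV}{\mathsf{PV}}
\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\Th}{\mathsf{Th}_\forall}
\newcommand{\val}{\mathsf{val}}
\newcommand{\best}{\mathsf{best}}
\newcommand{\tp}{\mathsf{top}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\zo}{\{0,1\}}

\title{On the Unprovability of $\NP$ Induction in $\Sot$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Buss's theories $\Sot$ and $\Tot$ are distinct unless every $\NP$ search problem is easy on average for polynomial-size circuits. Any one-way function also separates them. As far as we know, these are the first separations of the two theories from a generic hardness assumption about $\NP$.

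No relativizing argument can obtain the separation from worst-case hardness of $\NP$. We construct an oracle relative to which the polynomial hierarchy is infinite, and yet $\Sot$ together with the true universal sentences proves $\Tot$. Relative to the same oracle, $\Ptime^{\NP}=\Ptime^{\NP[\log]}$.

Both results follow from new bounds on the number of counterexamples that a polynomial-time student needs to solve an optimization problem, a question going back to Kraj\'i\v{c}ek, Pudl\'ak and Sgall (1990).
\end{abstract}

\section{Introduction}

\subsection{Context and motivation}

Kraj\'i\v{c}ek, Pudl\'ak and Takeuti \cite{KPT91} proved that every second inclusion in the chain
\[
\PV_1\subseteq\Sot\subseteq\Tot\subseteq\mathsf{S}^2_2\subseteq\mathsf{T}^2_2\subseteq\cdots,
\]
starting with the first, is strict unless the polynomial hierarchy $\PH$ collapses. No comparable theorem is known for $\Sot\subseteq\Tot$, which compares induction over lengths with ordinary induction for $\NP$ predicates. Equality of these two theories implies $\Ptime^{\NP}=\Ptime^{\NP[\log]}$ \cite{Kra93} and $\mathsf{PLS}=\mathsf{FP}$ \cite{BK94}. Neither consequence is known to collapse $\PH$, or even to rule out one-way functions.

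Pudl\'ak \cite{Pud92} and Kraj\'i\v{c}ek \cite{Kra92} reduced the separation to a lower bound for a game. A polynomial-time \emph{student} looks for an optimal solution of an optimization problem, and a \emph{teacher} answers each suboptimal proposal with a better solution. If $\Sot=\Tot$, then every such problem has a successful student. Kraj\'i\v{c}ek, Pudl\'ak and Sgall \cite{KPS90} showed that, unless $\PH$ collapses, a student may need $N^{1-\varepsilon}$ counterexamples on instances of length $N$. This kind of argument uses a separate hard problem for each round, so it stops before the number of rounds reaches the length of the instance. Three questions have remained:
\begin{enumerate}[label=(\Alph*)]
\item Does a standard hardness assumption about $\NP$ rule out students with polynomially many rounds, and hence separate $\Sot$ from $\Tot$?
\item Does $\Sot=\Tot$ imply that $\PH$ collapses?
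\item Does $\Ptime^{\NP}=\Ptime^{\NP[\log]}$ imply that $\PH$ collapses?
\end{enumerate}

\subsection{Results}

We answer (A) positively, using average-case hardness. We then give a single oracle relative to which the implications in (B) and (C) fail, where (B) is taken over the true universal sentences.

\paragraph{Formalizations.}
An \emph{optimization problem} consists of a polynomial $p$ and a polynomial-time function $\val(x,w)\in\mathbb N$, where $x$ is an instance and $w\in\zo^{p(|x|)}$ is a solution. Infeasible solutions can be given value $0$. A \emph{counterexample} to $w$ is any $w'$ with $\val(x,w')>\val(x,w)$. A \emph{student} for the problem is a deterministic algorithm that receives $x$, proposes solutions, and is given a counterexample after each proposal that is not optimal. It must propose an optimal solution within total time $\poly(|x|)$, however the counterexamples are chosen. We always write $N=|x|$.

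An $\NP$ relation $R$ is \emph{easy on average} if, for all $n,K\geq1$, some circuit of size $\poly(n,K)$ finds an $R$-witness for all but at most $2^n/K$ of the $n$-bit strings that have one. We say that \emph{$\NP$ is hard on average} if some $\NP$ relation is not easy on average. This asks for hardness only on an inverse-polynomial fraction of the inputs, and only infinitely often. See \cite{IL90,BT06} for the relation to other samplable distributions.

Let $\Th$ be the set of true universal sentences in the language of $\PV$. For an oracle $O$, let $\Th(O)$ be the corresponding set in the language with an extra predicate $\alpha$, interpreted as $O$.

\begin{thm}\label{thm:sep}
Suppose that $\NP$ is hard on average, or that there is a one-way function secure against probabilistic polynomial time. Then $\Sot+\Th\nvdash\Tot$. In particular, $\Sot\neq\Tot$.
\end{thm}

The proof resembles in outline the method that Chen, Li and Oliveira \cite{CLO25} used for circuit lower bounds in intuitionistic $\Sot$. A witnessing theorem turns a hypothetical proof into an efficient algorithm. That algorithm is run on an object in which an $\NP$ instance has been planted, and its answer yields an upper bound for $\NP$. In \cite{CLO25} the algorithm refutes a co-nondeterministic circuit. Here it is a student, which refutes the teacher's claim that there is always a better solution. The resulting lower bounds are as follows.

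\begin{thm}\label{thm:students}
If $\NP$ is hard on average, then:
\begin{enumerate}[label=(\roman*)]
\item Some optimization problem has no student.
\item For every integer $c\geq1$, some optimization problem has a student that uses at most $N^c$ counterexamples, but no student that uses at most $N^c-1$.
\end{enumerate}
\end{thm}

To get past $N$ rounds, we pack more $\NP$ instances into a short string than the student has rounds. The instances overlap so little that the teacher's answers can be stored in a table, and the student is forced to solve one of them unaided.

The refuter of \cite{CLO25} can be iterated on shorter and shorter inputs, which gives a \emph{worst-case} upper bound. It is natural to try the same with a student, since that would answer (B). Our next theorem shows that no relativizing argument can do so.

\begin{thm}\label{thm:oracle}
There is an oracle $O$ with the following properties.
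\begin{enumerate}[label=(\roman*)]
\item \emph{[Students]} Relative to $O$, every optimization problem has a student that uses at most $2N/\log N$ counterexamples for all $N\geq2$.
\item \emph{[Collapses]} $\Sot(\alpha)+\Th(O)\vdash\Tot(\alpha)$, and $\Ptime^{\NP^O}=\Ptime^{\NP^O[\log]}$.
\item \emph{[Separations]} $\PH^O$ is infinite, and $\NP^O\nsubseteq\mathsf{SIZE}^O[2^{\varepsilon n}]$ for some $\varepsilon>0$.
\end{enumerate}
\end{thm}

Thus the $N^{1-\varepsilon}$ bound of \cite{KPS90} is close to the limit of what a relativizing proof can derive from an infinite hierarchy.

The oracle contains many random search problems, and it discloses the solutions of all but roughly a $1/t$ fraction of them to algorithms that run for $t$ steps. The student has more time than the function $\val$. From the point of view of $\val$, the problems that the student cannot solve therefore form a sparse random set. We show that such a set is unlikely to support a long sequence of counterexamples.

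\subsection{Related work}

Je\v{z}il and Tsintsilidas \cite{JT26} recently refined the hierarchy of \cite{KPS90} by allowing parallel proposals, and they separated theories between $\PV_1$ and $\Sot$ under a worst-case assumption. Theorem~\ref{thm:sep} concerns the next step, from $\Sot$ to $\Tot$. Buss and Pudl\'ak \cite{BP26} give a recent account of these games.

By \cite{BK94}, any assumption that makes $\mathsf{PLS}$ hard separates the two theories. Such hardness is known from structured cryptographic assumptions and relative to a random oracle \cite{HY17,BG20}, but to our knowledge not from one-way functions or from average-case hardness of $\NP$. In the other direction, Buhrman et al.\ \cite{BFKRV10} built an oracle with $\mathsf{TFNP}=\mathsf{FP}$ and an infinite hierarchy. That result concerns solutions that can be verified efficiently, whereas a student has to find a global optimum.

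Several of our tools come from earlier work. Simulating a teacher by tables over a Nisan--Wigderson design \cite{NW94} is due to Kraj\'i\v{c}ek \cite{Kra11}. It was developed in \cite{Pic15,PS21} to show unprovability of circuit lower bounds, and it is also the starting point of \cite{CLO25}. Our amplification step is a standard threshold direct product argument (cf.\ \cite{IJK09}). Angluin and Kharitonov \cite{AK95} used signatures to make a learner's queries useless. Oracles based on nested random restrictions were used by Impagliazzo \cite{Imp11} and by Hirahara and Nanashima \cite{HN21} to separate worst-case from average-case complexity. The proof of Lemma~\ref{lem:chain} is modeled on Razborov's proof of the switching lemma \cite{Raz95}.

\section{Preliminaries}

\subsection{Bounded arithmetic}\label{sec:ba}

We refer to \cite{Bus86,Kra95} for background. Our language is that of $\PV$, which has a symbol for every polynomial-time algorithm. Adding these symbols is conservative for both theories. The theory $\Tot$ has the induction axiom
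\[
\varphi(0)\wedge\forall i\,(\varphi(i)\to\varphi(i+1))\to\forall b\,\varphi(b)
\]
for every $\Sigma^b_1$ formula $\varphi$. In $\Sot$ the conclusion is weakened to $\forall b\,\varphi(|b|)$. In $\Sot(\alpha)$ and $\Tot(\alpha)$, the algorithms have access to a new predicate $\alpha$.

We use two standard facts, which hold with or without $\alpha$. First, $\Tot$ proves that every nonempty bounded $\Sigma^b_1$-definable set has a largest element. Second, $\Sot$ proves every $\Sigma^b_1$ formula equivalent to one of the form $\exists y\leq r\,\psi$, where $r$ is a term and $\psi$ is quantifier-free.

\subsection{Complexity theory}

Logarithms are in base $2$. The class $\Ptime^{\NP[\log]}$ allows logarithmically many adaptive $\NP$ queries, and $F\oplus B$ denotes the disjoint union of two oracles. An oracle circuit with an $s$-bit description has at most $s$ inputs and makes at most $s$ queries, each of length at most $s$.

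By Hoeffding's inequality, a sum of $k$ independent Boolean random variables exceeds its mean by at least $\gamma k$ with probability at most $e^{-2\gamma^2k}$. The same bound holds for deviations below the mean.

We also need the average-case depth hierarchy theorem.

\begin{thm}[H\aa stad, Rossman, Servedio and Tan \cite{HRST17}]\label{thm:hrst}
For every constant $d\geq2$ there are $\gamma>0$ and an explicit family of depth-$d$ read-once formulas such that every depth-$(d-1)$ circuit of size at most $2^{M^\gamma}$ agrees with the $M$-variable formula on at most a $1/2+o(1)$ fraction of the inputs.
\end{thm}

It is deduced in \cite{HRST17} that $\PH$ is infinite relative to a random oracle. The deduction is unaffected by an additional fixed oracle.

\begin{cor}\label{cor:random}
For every oracle $F$, with probability $1$ over a uniformly random oracle $B$, we have $\PH^B\nsubseteq\Sigma_k^{p,F\oplus B}$ for all $k$.
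\end{cor}

\begin{proof}
Take the usual unary test language in $\PH^B$, which on $1^n$ evaluates the depth-$(k+2)$ formula on $M=2^{\Omega(n)}$ bits of $B\cap\zo^n$. Whatever $F$ is, a $\Sigma_k^p$ oracle machine on input $1^n$ is a circuit of depth $k+1$ and size $2^{\poly(n)}$ in the bits of $B$. For large $n$ it therefore errs with probability at least $1/3$, conditioned on any setting of $B$ at the other lengths. Along a sufficiently sparse sequence of lengths, it errs somewhere with probability $1$. There are only countably many machines.
\end{proof}

\section{Unprovability of $\NP$ Induction in $\Sot$}

In this section we prove lower bounds against students and derive Theorem~\ref{thm:sep} from them.

\subsection{Lower bounds for students}

Consider an instance with optimum $t\geq1$ in which each of the values $1,\dots,t$ is attained. A \emph{slow teacher} answers a proposal of value $v<t$ with a solution of value $v+1$. A proposal is a \emph{jump} if its value is positive and exceeds the values of all earlier counterexamples.

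\begin{lem}\label{lem:jump}
A student that reaches the optimum after fewer than $t$ counterexamples from a slow teacher makes a jump.
\end{lem}

\begin{proof}
If there is no jump, then by induction the $j$-th counterexample has value at most $j$. The last proposal then has value less than $t$.
\end{proof}

We now define a problem in which a jump requires solving many $\NP$ instances. Fix an $\NP$ relation $R$. Given $n,K\geq1$, put
\[
k=2nK^3,\qquad m=kn,
\]
and let $q\leq2m$ be the least prime that is at least $m$. For an integer $i\geq1$, let $f_i\in\mathbb F_q[X]$ be the polynomial whose coefficients are the binary digits of $i$, and let
\[
S_i=\{(a,f_i(a)):0\leq a<m\}\subseteq\{0,\dots,m-1\}\times\mathbb F_q.
\]
For distinct $i,j\leq t$, the polynomial $f_i-f_j$ is nonzero and has degree at most $\log t$. Hence
\begin{equation}\label{eq:design}
|S_i\cap S_j|\leq\log t.
\end{equation}
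A \emph{seed} is a string $\sigma\in\zo^{mq}$ indexed by $\{0,\dots,m-1\}\times\mathbb F_q$. Its $i$-th \emph{block} $z_i=\sigma|_{S_i}$ has $m$ bits, which we read as $k$ strings of length $n$. Given a threshold $h\leq k$, a \emph{certificate} for a block $(x_1,\dots,x_k)$ is a list $(y_1,\dots,y_k)$ such that $R(x_j,y_j)$ holds for at least $h$ indices $j$.

The instances of the problem $\Pi_R$ are the tuples $(1^n,1^K,h,t,\sigma)$, with $h$ and $t$ in binary. A solution $(i,y_1,\dots,y_k)$ has value $i$ if $1\leq i\leq t$ and $(y_1,\dots,y_k)$ is a certificate for $z_i$. All other solutions have value $0$. This value is computable in polynomial time, and an instance has length
\begin{equation}\label{eq:length}
N=O\big((nK)^6+\log t\big).
\end{equation}

\begin{lem}\label{lem:upper}
Fix an algorithm that plays the role of the student, and let $4t\leq e^{nK}$. Suppose that, for all $h$ and $\sigma$ and against every teacher, it reaches an optimum of $(1^n,1^K,h,t,\sigma)$ in time $T$ using fewer than $t$ counterexamples. Then a circuit of size $\poly(n,K,t,T)$ finds an $R$-witness for all but at most $2^n/K$ of the $n$-bit strings that have one.
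\end{lem}

\begin{proof}
Let $L\subseteq\zo^n$ be the set of strings with a witness, let $\mu=|L|/2^n$, and let $\delta=1/K$. We may assume that $\mu>\delta$. Set $h=\lceil(\mu-\delta/2)k\rceil$.

\medskip\noindent\textbf{Locating a jump.}
By Hoeffding's inequality, a uniformly random block has no certificate with probability at most $e^{-\delta^2k/2}=e^{-nK}\leq1/(4t)$. So for at least $3/4$ of the seeds, all of $z_1,\dots,z_t$ have certificates. On these seeds, let the student play against the slow teacher that always supplies the lexicographically first certificate. By Lemma~\ref{lem:jump}, it makes a jump.

It follows that there is a fixed $i\leq t$ such that, for at least a $3/(4t)$ fraction of all seeds, every block has a certificate and the student makes a jump of value $i$. By averaging, fix the bits of $\sigma$ outside $S_i$ so that this event has probability at least $3/(4t)$ over the remaining bits $z=z_i\in\zo^m$.

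\medskip\noindent\textbf{Removing the teacher.}
Before a jump of value $i$, the teacher supplies certificates only for blocks $z_j$ with $j<i$. By \eqref{eq:design}, each of these blocks takes at most $t$ values as $z$ varies. We store the first certificate of each such value, or a mark that there is none. The table has at most $t^2$ entries.

Let $A(z)$ be the circuit that inserts $z$ into the seed and simulates the student for $T$ steps, taking the teacher's answers from the table. If the student proposes a solution of value $i$, then $A$ outputs the certificate in it. If an answer is missing from the table, then $A$ gives up. This circuit has size $\poly(n,K,t,T)$, and
\begin{equation}\label{eq:success}
\Pr_z[A(z)\text{ is a certificate for }z]\geq\frac3{4t}.
\end{equation}

\medskip\noindent\textbf{Planting one instance.}
Given $x\in\zo^n$, choose $j\in\{1,\dots,k\}$ at random, put $x$ in coordinate $j$ of an otherwise random block, and run $A$. Let $\pi(x)$ be the probability that the $j$-th output is a witness for $x$. Define
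\[
D=\{x\in L:\pi(x)<1/(4tk)\}.
\]
We claim that $|D|<\delta2^n$. Suppose not. If $A(z)$ is a certificate for $z$, then at least one of the following events occurs.
\begin{itemize}
\item The circuit $A$ finds a witness for a coordinate of $z$ that lies in $D$. The expected number of such coordinates is $k2^{-n}\sum_{x\in D}\pi(x)\leq1/(4t)$, so this event has probability at most $1/(4t)$.
\item At least $h$ coordinates of $z$ lie in $L\setminus D$. This set has density at most $\mu-\delta$, so by Hoeffding's inequality the event has probability at most $e^{-\delta^2k/2}\leq1/(4t)$.
\end{itemize}
Together these bounds contradict \eqref{eq:success}, which proves the claim.

Finally, repeat the experiment $4tkn$ times and output any witness that is found. For each $x\in L\setminus D$, this fails with probability at most $e^{-n}<2^{-n}$. Some fixed choice of the random bits therefore works for all of $L\setminus D$, and gives the required circuit.
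\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:students}]
Let $R$ be an $\NP$ relation that is not easy on average. The finitely many pairs $(n,K)$ for which $nK$ is small have no effect on this property, so we assume that $nK$ is large.

For Item (i), suppose that $\Pi_R$ has a student with running time $N^c$. Set $t=(nK)^{7c}+1$. By \eqref{eq:length} we have $N\leq(nK)^7$, so the student uses fewer than $t$ counterexamples. Also $4t\leq e^{nK}$. Lemma~\ref{lem:upper} now shows that $R$ is easy on average, a contradiction.

For Item (ii), remove $t$ from the instances of $\Pi_R$ and define it to be $N^c$. The length $N$ does not depend on which seed is chosen. All values lie in $\{0,\dots,N^c\}$, so the student that always proposes the latest counterexample needs at most $N^c$ of them. If some student needed at most $N^c-1$, then the proof of Lemma~\ref{lem:upper} would apply with $t,T\leq\poly(n,K)$, and $R$ would again be easy on average.
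\end{proof}

The tables make this argument non-uniform. With a one-way function, the teacher can instead be simulated uniformly.

\begin{prop}\label{prop:owf}
If there is a one-way function secure against probabilistic polynomial time, then some optimization problem has no student.
\end{prop}

\begin{proof}
By Rompel's theorem \cite{Rom90}, there is a signature scheme that is existentially unforgeable under adaptive chosen-message attacks. An instance consists of $1^\lambda$ and a public key. A solution $(i,\tau)$ has value $i$ if $1\leq i<2^\lambda$ and $\tau$ is a valid signature of $i$. Otherwise it has value $0$.

For a properly generated key, the optimum is $2^\lambda-1$, and a slow teacher can be simulated with the signing oracle. By Lemma~\ref{lem:jump}, a student makes a jump whenever $\lambda$ is large. A jump contains a valid signature of a message that was never submitted to the oracle, which contradicts unforgeability.
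\end{proof}

\subsection{Unprovability of induction via student lower bounds}

We use Buss's witnessing theorem in its relativized form.

\begin{thm}[Witnessing Theorem \cite{Bus86,Kra95}]\label{thm:buss}
If $\psi$ is quantifier-free and $\Sot(\alpha)\vdash\forall x\,\exists y\,\psi(x,y)$, then there is a polynomial-time oracle algorithm that, for every interpretation of $\alpha$ and every $x$, outputs some $y$ satisfying $\psi(x,y)$.
\end{thm}

The passage from proofs to students is due to \cite{Pud92,Kra92}. We include it because our theory has the additional axioms $\Th$.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Assume that $\Sot+\Th\vdash\Tot$. We construct a student for an arbitrary optimization problem, which contradicts Theorem~\ref{thm:students} or Proposition~\ref{prop:owf}.

Let $w,w'$ range over $\zo^{p(|x|)}$. The set of attained values is bounded and $\Sigma^b_1$-definable, so $\Tot$ proves
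\[
\forall x\,\exists w\,\forall w'\ \val(x,w')\leq\val(x,w).
\]
This sentence is therefore provable in $\Sot+\forall v\,\theta(v)$ for a single true sentence $\forall v\,\theta(v)$ with $\theta$ quantifier-free. Use $\alpha$ to encode the bits of a function $g$ from solutions to solutions. Substituting $g(w)$ for $w'$ gives
\[
\Sot(\alpha)\vdash\forall x\,\exists w\,\exists v\ \big(\neg\theta(v)\vee\val(x,g(w))\leq\val(x,w)\big).
\]
The first disjunct is always false. By Theorem~\ref{thm:buss}, a polynomial-time algorithm with access to any $g$ finds a solution $w$ such that $g(w)$ is not a counterexample to $w$.

The student runs this algorithm. Whenever a new value $g(w)$ is needed, it proposes $w$ and uses the teacher's answer. If one of these proposals is optimal, the student has succeeded. Otherwise it proposes the output of the algorithm. That output is optimal, because the teacher's answers extend to a function $g$ that gives a counterexample to every suboptimal solution.
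\end{proof}

\section{Provability of $\NP$ Induction Relative to an Oracle}

In this section we prove Theorem~\ref{thm:oracle}. We choose the oracle at random and show that each item holds with probability $1$.

\subsection{Two probabilistic lemmas}

Let $X$ be a finite set, let $W$ be a finite linear order, and let $T_w\subseteq X$ for each $w\in W$. One should think of $T_w$ as the secrets needed to produce the solution $w$, and of a set $U\subseteq X$ as the secrets that the student initially lacks. A sequence $w_1,\dots,w_m$ is a \emph{$U$-chain} if, for all $j\leq m$ and $w\in W$,
\begin{equation}\label{eq:chain}
T_w\cap U\subseteq T_{w_1}\cup\dots\cup T_{w_{j-1}}\quad\Longrightarrow\quad w<w_j.
\end{equation}
The bound in the next lemma does not depend on the sizes of $X$ and $W$.

\begin{lem}\label{lem:chain}
Let $s\geq3$, and suppose that $|T_w|\leq s$ for all $w$. Let $U$ contain each element of $X$ independently, each with probability at most $s^{-3}$. Then a $U$-chain of length $m$ exists with probability at most $s^{-m}$.
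\end{lem}

\begin{proof}
For $Y\subseteq X$, let $\tp(Y)$ be the largest $w$ with $T_w\cap Y=\emptyset$, if there is one. Fix a set $Y_0$ that has a $Y_0$-chain $w_1,\dots,w_m$. For $j=1,\dots,m$ define
\[
w_j^*=\tp(Y_{j-1}\setminus T_{w_j}),\qquad
Q_j=T_{w_j^*}\cap Y_{j-1},\qquad
Y_j=Y_{j-1}\setminus Q_j.
\]
The element $w_j^*$ exists and is at least $w_j$, and by its definition $Q_j\subseteq T_{w_j}$. We need two further properties.
\begin{itemize}
\item \emph{$Q_j$ is nonempty.} Otherwise $T_{w_j^*}\cap Y_0\subseteq Q_1\cup\dots\cup Q_{j-1}\subseteq T_{w_1}\cup\dots\cup T_{w_{j-1}}$, and \eqref{eq:chain} gives $w_j^*<w_j$.
\item \emph{$\tp(Y_j)=w_j^*$.} The set $T_{w_j^*}$ is disjoint from $Y_j$. No larger solution has this property, since $Y_j\supseteq Y_{j-1}\setminus T_{w_j}$.
\end{itemize}
So $Y_0$ can be rebuilt from $Y_m$ in $m$ steps, each of which adds to the current set $Y$ a nonempty subset of $T_{\tp(Y)}$.

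Put $\beta=1/(s^3-1)$. Adding an element to a set $Y$ multiplies $\Pr[U=Y]$ by at most $\beta$, so
\[
\Pr[U=Y_0]\leq\Pr[U=Y_m]\cdot\beta^{|Q_1|+\dots+|Q_m|}.
\]
Sum this bound over all sets $Y_m$ and all ways of carrying out the $m$ steps. At each step, the sum of $\beta^{|Q|}$ over the available sets $Q$ is at most $(1+\beta)^s-1\leq2s\beta\leq1/s$. The probabilities $\Pr[U=Y_m]$ sum to at most $1$, so the total is at most $s^{-m}$.
\end{proof}

\begin{lem}\label{lem:guess}
Let $(y_u)_u$ be independent random strings, each uniform on a set of size at least $4Q$. Suppose that a deterministic algorithm learns about them only through at most $Q$ adaptive tests of the form ``is $y_u=y$?''. Then it gets a positive answer for at least $\ell$ different indices $u$ with probability at most $2^{-\ell}$.
\end{lem}

\begin{proof}
Call a test a \emph{hit} if it is the first positive test for its index. Given the earlier answers, a string that has not been hit is uniform on at least $2Q$ values. Hence any specified $\ell$ of the tests are all hits with probability at most $(2Q)^{-\ell}$. There are at most $Q^\ell$ ways to specify them.
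\end{proof}

\subsection{The oracle and its students}

A \emph{position of order $n$} is a string $u\in\zo^{3n}$. For every $n\geq1$ and every such $u$, choose independently and uniformly
\[
y_u\in\zo^n,\qquad\rho_u\in[0,1],\qquad b_u\in\zo.
\]
The position is \emph{rare} if $\rho_u\leq2^{-n}$. It is \emph{empty} if it is rare and $b_u=0$. Define
\[
V=\{(u,y_u):u\text{ is not empty}\},\qquad
V_t=\{(u,y_u):u\text{ is not rare and }\rho_u>1/t\}.
\]
Then $V_1\subseteq V_2\subseteq\dots\subseteq V$.

The oracle is $O=V\oplus G$, where $G$ is defined by recursion on a \emph{level} $t$. Let $C$ be an oracle circuit that outputs a number and has a description of fewer than $t$ bits. Let $H$ be an arbitrary finite set of pairs. The \emph{simulated value} of an input $w$ is the output of $C$ on $w$ when queries to $V$ are answered by $V_t\cup H$ and queries to $G$ are answered by $G$. Let $\best(t,C,H)$ be the pair $(v,w)$ in which $v$ is the largest simulated value and $w$ is the first input attaining it. We put the level-$t$ query $\langle1^t,C,H,i\rangle$ into $G$ exactly when the $i$-th bit of $\best(t,C,H)$ is $1$. No other strings are in $G$.

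The circuit $C$ can only ask queries of level less than $t$, so the recursion is well founded. It also shows that
\begin{equation}\label{eq:local}
\text{the answers of $G$ at levels at most $t$ are determined by $V_1,\dots,V_t$.}
\end{equation}

\begin{thm}[Restatement of Theorem~\ref{thm:oracle} Item (i)]\label{thm:fewrounds}
With probability $1$, every optimization problem relative to $O$ has a student with oracle $O$ that uses at most $2N/\log N$ counterexamples for all $N\geq2$.
\end{thm}

\begin{proof}
There are countably many clocked oracle machines, so it suffices to treat one of them as the function $\val$. There is a polynomial $s=s(N)\geq N$ such that from $x$ we can compute, in polynomial time and without the oracle, an oracle circuit $C_x$ for $\val(x,\cdot)$ whose description has at most $s$ bits. Assume that $N\geq16$, and put $t=s^4$. A position of order $n$ is \emph{short} if $2^n<t$, and \emph{long} otherwise.

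\medskip\noindent\textbf{The student.}
After receiving counterexamples $w_1,\dots,w_r$, where $r\geq0$, the student computes its next proposal as follows.
\begin{enumerate}
\item Let $H$ consist of all pairs of $V$ at short positions, found by exhaustive search, and all pairs of $V$ that $C_x$ queries on the inputs $w_1,\dots,w_r$.
\item Use $G$ to obtain $(v,w)=\best(t,C_x,H)$.
\item Evaluate $C_x(w)$ with the real oracle. If the result is at least $v$, propose $w$. Otherwise add to $H$ the pairs of $V$ queried in this evaluation, and return to Step 2.
\end{enumerate}
Call a solution \emph{covered} if every pair of $V$ queried in its real evaluation belongs to $V_t\cup H$. Since $V_t\cup H\subseteq V$, the real and simulated evaluations of a covered solution coincide. This has two consequences:
\begin{enumerate}[label=(\alph*)]
\item The proposal is at least as good as every solution that is covered after Step 1.
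\item Each return to Step 2 adds to $H$ a new pair $(u,y_u)\notin V_t$ with $u$ long.
\end{enumerate}

\begin{clm}\label{clm:rounds}
Let $m=\lceil2N/\log N\rceil$. With probability at least $1-2^{-N}$, no play on an instance of length $N$ contains $m$ counterexamples.
\end{clm}

\begin{proof}
Fix $x$. Condition on all strings $y_u$, on the set of empty positions, and on $V_1,\dots,V_s$. By \eqref{eq:local}, this determines the real evaluation of $C_x$ on every input. Order the solutions by value, breaking ties lexicographically. Let $T_w$ be the set of long positions $u$ such that $(u,y_u)\in V\setminus V_s$ and this pair is queried in the evaluation of $C_x(w)$. Then $|T_w|\leq s$. Put
\[
X=\bigcup_wT_w,\qquad U=\{u\in X:(u,y_u)\notin V_t\}.
\]

The conditioning acts on each position separately, so the positions remain independent. For $u\in X$ of order $n$ we have $2^{-n}\leq1/t$. All that the conditioning says about $(\rho_u,b_u)$ is that $\rho_u\leq1/s$ and that $u$ is not empty. Therefore
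\[
\Pr[u\in U]=\frac{1/t-2^{-n-1}}{1/s-2^{-n-1}}\leq\frac st=s^{-3}.
\]

Suppose that $w_1,\dots,w_m$ are the counterexamples in some play. If $T_w\cap U\subseteq T_{w_1}\cup\dots\cup T_{w_{j-1}}$, then $w$ is covered after Step 1 of the computation of the $j$-th proposal. By (a), that proposal is at least as good as $w$, and $w_j$ is strictly better. So $w_1,\dots,w_m$ is a $U$-chain. By Lemma~\ref{lem:chain}, such a chain exists with probability at most $s^{-m}\leq2^{-2N}$. A union bound over $x$ completes the proof.
\end{proof}

\begin{clm}\label{clm:time}
With probability at least $1-2^{-N}$, for all $x\in\zo^N$, all $r\leq N$ and all $w_1,\dots,w_r$, the procedure returns to Step 2 fewer than $3s^2$ times.
\end{clm}

\begin{proof}
Fix $x,w_1,\dots,w_r$. Condition on all the random choices except the strings $y_u$ for which $u$ is long and $\rho_u\leq1/t$. By \eqref{eq:local}, this determines every answer of $G$ that the procedure can receive. The procedure thus learns about the remaining strings only through queries to $V$, each of which can be answered by one test as in Lemma~\ref{lem:guess}.

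Stop the procedure when it has returned $\ell=3s^2$ times. By then it has made at most $(r+\ell)s\leq4s^3$ tests, while each of the remaining strings has at least $t\geq16s^3$ possible values. By (b) and Lemma~\ref{lem:guess}, it returns $\ell$ times with probability at most $2^{-3s^2}$. There are at most $2^{2s^2}$ choices of $(x,w_1,\dots,w_r)$, and the claim follows.
\end{proof}

By the Borel--Cantelli lemma, with probability $1$ the conclusions of both claims hold for all large $N$. For these $N$ the student receives at most $m-1\leq2N/\log N\leq N$ counterexamples and runs in polynomial time. Optimal solutions of the finitely many remaining instances can be stored in its program.
\end{proof}

\subsection{Provability of induction via students}

\begin{prop}\label{prop:collapse}
Let $O$ be any oracle relative to which every optimization problem has a student. Then $\Sot(\alpha)+\Th(O)\vdash\Tot(\alpha)$ and $\Ptime^{\NP^O}=\Ptime^{\NP^O[\log]}$.
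\end{prop}

\begin{proof}
Fix a problem and a student for it. Call a list of solutions \emph{legal} for $x$ if each entry is a counterexample to the proposal that the student computes from $x$ and the preceding entries. Legality is decidable in polynomial time with oracle $O$, and legal lists have polynomially bounded length. The proposal that follows a longest legal list is optimal.

This reasoning can be carried out in $\Sot(\alpha)+\Th(O)$. The bound on the length of legal lists is a true universal sentence. Length induction on the $\Sigma^b_1(\alpha)$ formula ``there is a legal list with $j$ entries'' then gives a legal list that cannot be extended. So the theory proves that every instance has an optimal solution.

Now let $\varphi(i,a)$ be a $\Sigma^b_1(\alpha)$ formula with parameter $a$. By Section~\ref{sec:ba}, we may take it to be $\exists y\leq r(i,a)\,\psi(i,y,a)$ with $\psi$ quantifier-free. On the instance $(a,b)$, give the solution $(i,y)$ value $i+1$ if $i\leq b$, $y\leq r(i,a)$ and $\psi(i,y,a)$ hold, and value $0$ otherwise. Argue in the theory, assuming $\varphi(0,a)$ and the induction step. An optimal solution $(i,y)$ has positive value, so $\varphi(i,a)$ holds. If $i<b$, the induction step gives a better solution. Hence $i=b$, which proves the induction axiom for $\varphi$.

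For the second statement, consider a polynomial-time machine with an $\NP^O$ oracle, padded so that the number of queries depends only on the input length. Following Krentel \cite{Kre88}, a solution is a sequence of answers together with a witness for each query answered ``yes''. Its value is the sequence of answers read as a binary number, first answer most significant, or $0$ if some witness is invalid. When all witnesses are valid, the first wrong answer must be a ``no''. So the optimum value is the correct sequence of answers.

Using binary search with logarithmically many $\NP^O$ queries, find the largest length $j$ of a legal list. Then ask whether there is a legal list of length $j$ such that the machine accepts when its answers are read from the value of the student's next proposal. This last query decides whether the machine accepts.
\end{proof}

Item (ii) of Theorem~\ref{thm:oracle} follows from Theorem~\ref{thm:fewrounds} and Proposition~\ref{prop:collapse}.

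\subsection{Worst-case lower bounds relative to the oracle}

\begin{thm}[Restatement of Theorem~\ref{thm:oracle} Item (iii)]
With probability $1$, $\PH^O$ is infinite and $\NP^O\nsubseteq\mathsf{SIZE}^O[2^{\varepsilon n}]$ for some $\varepsilon>0$.
\end{thm}

\begin{proof}
For $n\geq4$, $x\in\zo^n$ and $1\leq j\leq n^2$, the $j$-th \emph{row of $x$} consists of the $2^n$ positions that begin with $x$ followed by the $j$-th string of length $n$. A row is \emph{good} if it contains exactly one rare position. Rows are good independently, each with probability $(1-2^{-n})^{2^n-1}\geq1/e$. Since $\sum_n2^n(1-1/e)^{n^2}$ converges, with probability $1$ all but finitely many $x$ have a good row. Fix numbers $\rho_u$ for which this holds, and let $u_x$ be the rare position in the first good row of $x$.

\medskip\noindent\textbf{The hierarchy.}
Let $B$ be the set of strings $x$ of length at least $4$ for which an odd number of rows contain an empty position. A position $u$ is empty exactly when no pair $(u,y)$ lies in $V$. Hence $B\in\PH^O$, and so $\PH^B\subseteq\PH^O$.

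Fix all remaining random choices except the bits $b_{u_x}$. Flipping $b_{u_x}$ changes whether $x\in B$ and has no other effect on $B$. Thus $B$ is a uniformly random oracle with finitely many of its bits fixed, and events of probability $1$ for a random oracle still have probability $1$ for $B$.

By \eqref{eq:local}, the set $G$ is now fixed. The answer of $V$ to a query $(u,y)$ is either a constant, or $B(x)$, or $1-B(x)$, where $x$ is the first third of $u$. Let $F$ be a fixed oracle that contains $G$ and records which case applies to each query. Then $O\in\Ptime^{F\oplus B}$. If $\PH^O=\Sigma_k^{p,O}$, it follows that $\PH^B\subseteq\Sigma_k^{p,F\oplus B}$. By Corollary~\ref{cor:random}, this has probability $0$.

\medskip\noindent\textbf{Circuit size.}
The set of nonempty positions is in $\NP^O$. Let $n$ be large, and let $P$ be a fixed set of $M=2^{\lfloor n/2\rfloor}$ positions $u_x$ of order $n$. This time, fix all random choices except $y_u$ and $b_u$ for $u\in P$. As these positions are rare, $G$ is again fixed.

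Take an oracle circuit with a description of at most $2^{n/4}$ bits, and evaluate it on every element of $P$. This needs at most $2^{3n/4}$ tests ``is $y_u=y$?'', and the bit $b_u$ has to be read only after a positive test for $u$. By Lemma~\ref{lem:guess}, applied for each setting of the bits, at least $M/2$ of them are read with probability at most $2^{-M/2}$. If fewer are read, the others are uniform given everything the evaluation has seen, so all outputs are correct with probability at most $2^{-M/2}$.

The probability that some such circuit is correct on length $3n$ is therefore at most $2^{2^{n/4}+1}\cdot2^{1-M/2}$. These bounds have a finite sum, so with probability $1$ there is no such circuit for all large $n$. This gives the theorem with $\varepsilon=1/13$.
\end{proof}

\section{Interpretation and Generalization of the Results}

\paragraph{The role of the assumption.}
Theorem~\ref{thm:sep} is conditional, and an unconditional proof of $\Sot\neq\Tot$ remains open. In the presence of $\Th$, some assumption is necessary. If $\Ptime=\NP$, then every problem has a student, and Proposition~\ref{prop:collapse} with the empty oracle gives $\Sot+\Th\vdash\Tot$.

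Similarly, Theorem~\ref{thm:oracle} does not refute the unrelativized implications in (B) and (C). It rules out proofs of them that relativize and, in the case of (B), tolerate true universal axioms. The witnessing argument of \cite{KPT91} has both features, and so does the proof of Theorem~\ref{thm:sep}. We do not know whether a single oracle can make $\mathsf S^i_2$ and $\mathsf T^i_2$ coincide for all $i$ while keeping $\PH$ infinite.

\paragraph{A natural problem without a student.}
Under either assumption of Theorem~\ref{thm:sep}, weighted Max-3SAT with binary weights has no student. To see this, take a circuit for $\val(x,\cdot)$ with $\ell$ output bits. Give weight $2^\ell$ to each clause describing a gate, and add a unit clause of weight $2^j$ for the $j$-th output bit, $0\leq j<\ell$. An assignment that violates a gate clause is beaten by the correct evaluation of the circuit on the same input, so this counterexample can be produced without a teacher. The other assignments are ordered exactly as their inputs are ordered by $\val$. A student for weighted Max-3SAT would thus give a student for every optimization problem.

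\end{document}
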